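# Network unreliability in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the probability that a graph disconnects under independent edge failures, to relative error $\varepsilon$, in time $\tilde O(m+\min\{n^{1-c},m^{19/20}\}\,\varepsilon^{-2})$, where $c>0$ is an absolute constant. The failure probabilities may differ between edges. This improves the bounds $m^{1+o(1)}\varepsilon^{-O(1)}$ of Cen, Li and Panigrahi and $\tilde O(n^2\varepsilon^{-2})$ of Karger. The main tool is a near-linear-time reduction of any graph to $k$ vertices that preserves unreliability in expectation, with relative variance $O(k^{-1/10})$.

## 1. Introduction

Let $G$ be an undirected graph with $n$ vertices and $m$ edges. Each edge $e$ fails independently with probability $p_e$. The *unreliability* $U(G)$ is the probability that the surviving graph is disconnected.

Karger [9] gave the first fully polynomial randomized approximation scheme for $U(G)$. The main later bounds, stated for a common failure probability, are as follows.

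| Source | Time for relative error $\varepsilon$ |
|---|---|
| Harris and Srinivasan [8] | $n^{3+o(1)}\varepsilon^{-2}$ |
| Karger [14], building on [12, 13] | $\tilde O(n^2\varepsilon^{-2})$ |
| Cen, He, Li and Panigrahi [4] | $m^{1+o(1)}\varepsilon^{-2}+\tilde O(n^{3/2}\varepsilon^{-3})$ |
| Cen, Li and Panigrahi [5] | $m^{1+o(1)}\varepsilon^{-O(1)}$ |

Zheng's recent scheme for hypergraphs [18] does not improve these bounds on graphs. The authors of [5] ask whether their factor $m^{o(1)}$ can be made polylogarithmic. We show that it can. We also show that the dependence on $\varepsilon$ can be made additive.

**Theorem 1.** There are an absolute constant $c>0$ and a randomized algorithm with the following guarantee. Given $G$, arbitrary failure probabilities and $\varepsilon\in(0,1/2)$, it returns a number in $(1\pm\varepsilon)U(G)$ with probability at least $3/4$, in time
$$\tilde O\big(m+\min\{n^{1-c},\,m^{19/20}\}\,\varepsilon^{-2}\big).$$

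In particular, the time is $\tilde O(m)$ for every $\varepsilon\ge m^{-1/40}$. Up to logarithmic factors, this is the time needed to read the input. Taking medians amplifies the success probability as usual.

Theorem 1 rests on the following reduction.

**Theorem 2.** There are constants $C_0,k_0$ such that, given $G$ and $k\ge k_0$, one can compute in expected time $\tilde O(m)$ a random graph $H$ with at most $k$ vertices, together with failure probabilities, such that
$$\mathbb E\,U(H)=U(G),\qquad \operatorname{Var}U(H)\le C_0\,k^{-1/10}\,U(G)^2 .$$

**Method.** Karger [12, 13] observed that random contraction, with a compensating change in the failure probabilities, preserves unreliability in expectation. Shrinking the graph by a constant factor in this way can cost constant relative variance, which forces the recursion to branch.

We contract only edges whose ends are certified to be separated with probability much smaller than $U(G)$. The same shrinkage then costs relative variance $O(n^{-1/10})$. The certificate combines a short simulation with a sum over near-minimum cuts. Its correctness relies on Lemma 5, a version of the Harris–Srinivasan differential equation that applies to unreliability itself.

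**Conventions.** The notation $\tilde O$ hides powers of $\log(m/\varepsilon)$. We charge unit cost for real arithmetic, comparisons, $\exp$, $\ln$ and uniform random numbers, and do not analyse bit complexity. The constants are large and are not optimized. "Large $n$" means larger than an absolute constant.

We always contract edges with $p_e=0$, delete loops and edges with $p_e=1$, and merge parallel edges by multiplying their failure probabilities. A single vertex has $U=0$ and a disconnected graph has $U=1$. We therefore assume that $G$ is simple and connected, with $n\ge2$.

The *relative variance* of $X$ is $\operatorname{Var}X/(\mathbb EX)^2$. Composing two unbiased stages with relative variances at most $v$ and $v'$ gives relative variance at most $(1+v)(1+v')-1$.

## 2. The contraction process

Give each edge the weight $w_e=\ln(1/p_e)$ and an independent Poisson clock of rate $w_e$. Let $\Pi_t$ be the partition of the vertices into components of the edges that have rung by time $t$. An edge is *separated* if its ends lie in different blocks.

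Let $K_t=|\Pi_t|$, and let $W_t$ be the total weight of the separated edges. The process is a finite Markov chain. For each separated $e$ it jumps at rate $w_e$ from $\Pi$ to $\Pi/e$, the partition obtained by merging the two blocks joined by $e$. In particular, $\frac{d}{dt}\mathbb EK_t=-\mathbb EW_t$.

A *cut* is the set of edges crossing a nontrivial bipartition. Define
$$u(t)=\Pr(K_t\ge2),\qquad s_e(t)=\Pr(e\text{ is separated at time }t),\qquad z(t)=\sum_{\text{cuts }C}\mathrm e^{-t\,w(C)}.$$
Write $u=u(1)=U(G)$. Exactly $2^{K_t-1}-1$ cuts have had no ring by time $t$, so $z(t)=\mathbb E[2^{K_t-1}-1]$. The function $s_e$ is nonincreasing, and independence of increments gives
$$s_e(t+t')\le s_e(t)\,s_e(t').\tag{1}$$

Let $\lambda$ be the minimum cut weight, and put
$$\ell=\ln n,\qquad L=\lambda+\ell,\qquad A=\ln(1/u).$$

The first lemma is a form of the standard contraction estimate.

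**Lemma 3.** For integers $j\ge2$ and $t,s\ge0$,
$$\mathbb E\binom{K_{t+s}}{j}\le \mathrm e^{-j\lambda s/2}\,\mathbb E\binom{K_t}{j}.$$

*Proof.* When $K_t\ge2$ we have $W_t\ge\lambda K_t/2$. Hence
$$\frac d{dt}\mathbb E\binom{K_t}j=-\mathbb E\Big[W_t\binom{K_t-1}{j-1}\Big]\le-\frac{j\lambda}2\,\mathbb E\binom{K_t}j.\qquad\square$$

The case $j=2$, together with the failure of one minimum cut, gives
$$\mathrm e^{-\lambda t}\le u(t)\le n^2\mathrm e^{-\lambda t},\qquad\text{and hence}\qquad A+\ell\le L\le3(A+\ell).\tag{2}$$

The next lemma uses single-vertex cuts. The papers [5, 8] use these cuts similarly to bound $z$ from below.

**Lemma 4.** Suppose a connected graph has $k\ge2$ vertices, weighted degrees $d_i$, total weight $W$ and unreliability $v$. Then
$$\sum_i\mathrm e^{-d_i}\le\frac{3v}{1-v},\qquad 2W\ge k\ln\frac{k(1-v)}{3v}.$$

*Proof.* Order the vertices so that $d_1\le\dots\le d_k$. Let $X$ count the isolated vertices of the surviving graph, and let $\mu=\mathbb EX=\sum_i\mathrm e^{-d_i}$.

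For $i<j$, convexity gives $\mathrm e^{w_{ij}}-1\le(w_{ij}/d_i)\,\mathrm e^{d_i}$. The covariance of the two isolation indicators is therefore
$$\mathrm e^{-d_i-d_j}(\mathrm e^{w_{ij}}-1)\le (w_{ij}/d_i)\,\mathrm e^{-d_i}.$$
Summing gives $\operatorname{Var}X\le3\mu$. Thus $v\ge\Pr(X>0)\ge\mu^2/\mathbb EX^2\ge\mu/(\mu+3)$, which is the first claim. The second follows because $\mu\ge k\,\mathrm e^{-2W/k}$ by convexity. $\square$

Harris and Srinivasan [8, Section 7] bound the speed of contraction by tracking the expected number of failed cuts as the graph shrinks. We apply their idea to the conditional probability of connection. This needs no assumption on $u$.

**Lemma 5.** For $0\le t<1$,
$$u(t)\le u+\tfrac32\,u\,(n/u)^{\sqrt{1-t}},\qquad (1-t)\,|u'(1)|\le3u\,(n/u)^{\sqrt{1-t}}.$$

*Proof.* Let $R(\Pi,s)$ be the probability that the chain started at $\Pi$ has one block after time $s$. Put $R_t=R(\Pi_t,1-t)$, so that $\mathbb E[1-R_t]=u$. Let $k(\Pi)=|\Pi|$ if $|\Pi|\ge2$, and $k(\Pi)=0$ otherwise. Define
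$$X_t=k(\Pi_t)R_t,\qquad \varphi(t)=\mathbb EX_t=\mathbb E[K_t;\ K_t\ge2,\ K_1=1]>0.$$

The backward equation is $\partial_sR(\Pi,s)=\sum_ew_e\big(R(\Pi/e,s)-R(\Pi,s)\big)$, with the sum over separated edges. Hence
$$\varphi'(t)=\mathbb E\sum_ew_e\big(k(\Pi_t/e)-k(\Pi_t)\big)R(\Pi_t/e,1-t)\le-\mathbb E[W_tR_t].$$
The inequality holds because a merge lowers $k$ by at least one and does not lower $R$.

Apply Lemma 4 to the quotient of $G$ by $\Pi_t$, with weights $(1-t)w$. This gives
$$2(1-t)W_tR_t\ge X_t\ln\frac{X_t}{3(1-R_t)},$$
where both sides are read as zero if $K_t=1$. By the log-sum inequality,
$$\varphi'(t)\le-\frac{\varphi(t)}{2(1-t)}\ln\frac{\varphi(t)}{3u}.$$
So $(1-t)^{-1/2}\ln(\varphi(t)/(3u))$ is nonincreasing. Since $\varphi(0)\le n$, we obtain
$$\varphi(t)\le3u\,(n/u)^{\sqrt{1-t}}.$$
The first claim follows from $u(t)-u=\Pr(K_t\ge2,\ K_1=1)\le\varphi(t)/2$.

For the second claim, retain each ring independently with probability $\theta\le1$. If the rings connect $\Pi$, then some $|\Pi|-1$ of them suffice. Therefore $R(\Pi,\theta s)\ge\theta^{|\Pi|-1}R(\Pi,s)$. Differentiating at $\theta=1$ gives $s\,\partial_sR\le(|\Pi|-1)R$. Since $1-u(t+s)=\mathbb E R(\Pi_t,s)$, it follows that $(1-t)|u'(1)|\le\varphi(t)$. $\square$

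For $n\ge3$, taking $1-t=L^{-2}$ and using (2) yields
$$u(1-L^{-2})\le6u,\qquad |u'(1)|\le9L^2u.\tag{3}$$

Next we show that a little extra time turns a constant probability of connection into an exponential tail for $K_t$. The inequality is in the spirit of Maurey's property $(\tau)$ [16] and of the inequalities in [1, 17].

**Lemma 6.** For $\kappa\ge1$ and $t>0$, we have $\mathbb E\,\kappa^{K_{\kappa t}}\le\kappa/(1-u(t))$.

*Proof.* Let $h(\Pi,s)=\mathbb E[\kappa^{-K_s}\mid\Pi_0=\Pi]$. Merging two initial blocks lowers the final number of blocks by zero or one. Hence $r_e=h(\Pi/e,s)/h(\Pi,s)$ lies in $[1,\kappa]$.

For $0\le x\le t$, put $\psi(x)=\mathbb E[1/h(\Pi_{\kappa x},t-x)]$. The backward equation gives
$$\psi'(x)=\mathbb E\Big[\frac1h\sum_ew_e\big(\kappa(r_e^{-1}-1)+r_e-1\big)\Big]
=\mathbb E\Big[\frac1h\sum_ew_e(r_e-1)(1-\kappa/r_e)\Big]\le0 .$$
Thus $\mathbb E\kappa^{K_{\kappa t}}=\psi(t)\le\psi(0)=1/\mathbb E\kappa^{-K_t}\le\kappa/(1-u(t))$. $\square$

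Write $U(P)$ for the unreliability of $G$ under failure probabilities $P=(P_e)$. This is a multilinear polynomial. Its derivative $\partial_eU(P)$ is the probability that the surviving edges other than $e$ form exactly two components and that $e$ joins them. Consequently
$$|u'(1)|=\sum_ew_ep_e\,\partial_eU(p)\le\sum_ew_es_e(1)\le|z'(1)|.\tag{4}$$

**Lemma 7.** Let $P_e\in[0,1]$ be independent, with $\mathbb EP_e=p_e$ and $\mathbb EP_e^2=p_e^{2-\delta_e}$, where $0\le\delta_e\le\delta<1$. Then $\mathbb EU(P)=u$ and
$$\operatorname{Var}U(P)\le|u'(1)|\cdot\max_e\ \delta_e\,s_e(1-\delta).$$

*Proof.* By multilinearity, $\mathbb EU(P)=u$, and $\mathbb EU(P)^2$ depends only on the first two moments of each $P_e$. We may therefore assume that $P_e=p_e^{1-\delta_e}$ with probability $p_e^{\delta_e}$, and $P_e=0$ otherwise. Then
$$\operatorname{Var}P_e=p_e^{2-\delta_e}(1-p_e^{\delta_e})\le\delta_ew_ep_e\cdot p_e^{1-\delta}.$$

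The derivative $\partial_eU(P)$ is at most the probability that the edges other than $e$ fail to connect the ends of $e$. That probability is increasing in $P$, and $P_f\le p_f^{1-\delta}$ for all $f$. Hence $p_e^{1-\delta}\partial_eU(P)\le s_e(1-\delta)$ for every outcome of $P$.

The Efron–Stein inequality now gives
$$\operatorname{Var}U(P)\le\sum_e\operatorname{Var}(P_e)\,\mathbb E\big[(\partial_eU(P))^2\big]\le\sum_e\delta_es_e(1-\delta)\,w_ep_e\,\mathbb E\,\partial_eU(P).$$
Since $\mathbb E\,\partial_eU(P)=\partial_eU(p)$, the equality in (4) completes the proof. $\square$

## 3. Sums over near-minimum cuts

We first fix a constant. Let
$$g(a)=\frac{a^3-2a^2+a+1}{2(1+a)^2}.$$
The identity
$$10(1+a)^2\big(g(a)-\tfrac1{10}\big)=\big(a-\tfrac43\big)^2\big(5a+\tfrac73\big)+\tfrac{9a-4}{27}$$
shows that $(g(a)-\frac1{10})/(1+a)$ is positive on $[\frac12,\infty)$. This ratio is continuous and tends to $\frac12$. We can therefore fix $\eta\in(0,\frac1{100}]$ such that
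$$g(a)\ge\tfrac1{10}+21\eta(1+a)\qquad\text{for all }a\ge\tfrac12.\tag{5}$$

Call a cut *small* if its weight is at most $(\frac32-\eta)\lambda$. A cut *2-respects* a spanning tree if it contains at most two tree edges. A family $\mathcal T$ of spanning trees is *covering* if every small cut 2-respects some member. The next lemma follows Karger's method [11].

**Lemma 8.** In time $\tilde O(m)$ one can compute the weight of a cut and a family $\mathcal T$ of $O(\ell)$ spanning trees. With probability $1-O(n^{-10})$, the weight equals $\lambda$ and $\mathcal T$ is covering.

*Proof.* We use three published results.

- A minimum cut can be found in time $\tilde O(m)$ with probability $1-n^{-10}$ [11].
- Suppose unit edges are sampled independently and every cut has expected size at least a sufficiently large multiple of $\xi^{-2}\ln n$. Then, with probability $1-O(n^{-10})$, all cuts are within a factor $1\pm\xi$ of their expectations [10].
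- In a $k$-edge-connected multigraph with $M$ edges, one can find $k$ spanning trees using each edge at most twice in time $\tilde O(kM)$ ([7]; see also [4, Section 3]).

Compute $\lambda$ and set $\xi=\eta/4$. Scale the weights so that the minimum cut is a sufficiently large integer $N=O(\ell)$, and truncate every weight at $N$. Truncation preserves the minimum cut value and increases no cut.

Round each weight independently to an adjacent integer, preserving its mean. With the stated probability, every cut is preserved within $1\pm\xi$. Pack $\lceil(1-\xi)N\rceil$ trees in the resulting multigraph. A small cut then has on average at most
$$2(1+\xi)(\tfrac32-\eta)/(1-\xi)<3$$
edges per tree. If the packing fails, return any spanning tree. $\square$

For a spanning tree $T$, let $Z_T=\sum_C\mathrm e^{-w(C)}$, summed over the cuts that 2-respect $T$. Let $Z_{T,e}$ be the part of this sum with $e\in C$.

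**Lemma 9.** One can compute $Z_T$ and all $Z_{T,e}$ in time $\tilde O(m)$. In time $\tilde O(m+N)$ one can also draw $N$ independent 2-respecting cuts with probabilities $\mathrm e^{-w(C)}/Z_T$, each specified by its tree edges.

*Proof.* We adapt the heavy-path sweep used for minimum cuts in [3]. By heavy-path decomposition, number the tree edges $1,\dots,n-1$ so that the tree path $Q_e$ between the ends of each edge $e$ is a union of $O(\log n)$ intervals. Add a dummy index $0$ that lies on no path.

Pairs $0\le i<j<n$ correspond bijectively to 2-respecting cuts. The edge $e$ lies in the cut $(i,j)$ if and only if exactly one of $i,j$ lies in $Q_e$. This condition describes $O(\log^2n)$ disjoint rectangles. So the matrix of values $\mathrm e^{-w(C)}$ arises from the all-ones matrix by multiplying the rectangles of each $e$ by $p_e$.

Sweep over $i$, storing the current row in a segment tree that supports range multiplication and range sums. Multiply by $p_e$ when a rectangle of $e$ begins, and divide by $p_e$ when it ends. Summing the entries $j>i$ of each row gives $Z_T$ in $O(m\log^3n)$ operations.

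The sequence of operations does not depend on the values $p_e$, so it is an arithmetic circuit. Reverse-mode differentiation (Baur and Strassen [2]) computes all first partial derivatives of a circuit at a constant multiple of its cost. This yields every $Z_{T,e}=p_e\,\partial Z_T/\partial p_e$.

To sample, first draw all $N$ row indices using the row sums. Then repeat the sweep and draw each column by binary search on range sums. $\square$

Given $\mathcal T$, put $J_e=\sum_{T\in\mathcal T}Z_{T,e}$. Call $e$ *critical* if
$$J_e>\frac1{L\sqrt n}\sum_fw_fJ_f .$$
The critical edges can be found in time $\tilde O(m)$. By definition, their total weight is at most $L\sqrt n$.

## 4. Certifying that an edge is rarely separated

**Proposition 10.** Let $n$ be large, $u\le1-n^{-1/2}$ and $\ell\le D\le n^{\eta/4}$. Then $|u'(1)|=O(\ell Lu)$. Moreover, there is $t_0\in(0,1)$, depending only on $G$ and $D$, with the following properties.

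**(a)** $\sum_ew_es_e(t_0)\le2nL/D$.

**(b)** Let $\mathcal T$ be a covering family of $O(\ell)$ trees. If $e$ is not critical and $s_e(t_0)\le D^{-1+\eta/4}$, then
$$\frac{|u'(1)|}{L}\;s_e(1-1/L)=O(n^{-1/10})\,u^2 .$$

The algorithms below never need to know $t_0$ or $u$.

*Proof.* **Choice of $t_0$.** Put
$$\rho=\frac12\ln\frac{n(1-u)}{3u},\qquad\rho'=\rho-\frac12\ln D,\qquad t_0=\frac{\ln D}{\rho'}+\frac1L .$$
The hypotheses and (2) give $\ell/5\le\rho'\le\rho\le L/2$. Hence $t_0\le(1+\ln D)/\rho'<1$.

Every quotient of $G$ has unreliability at most $u$. So Lemma 4 gives $W_t\ge\rho'K_t$ whenever $K_t\ge n/D$. It follows that $W_t\ge\rho'(K_t-n/D)$ always, and therefore
$$\mathbb EK_t\le n/D+n\,\mathrm e^{-\rho't}.$$
Since $W_t$ is nonincreasing,
$$\frac{\mathbb EW_{t_0}}L\le\int_{t_0-1/L}^{t_0}\mathbb EW_t\,dt\le\mathbb EK_{t_0-1/L}\le\frac{2n}D .$$
This proves (a).

Now let $e$ be as in (b). By (1), for large $n$,
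$$s_e(t)\le s_e(t_0)^{\lfloor t/t_0\rfloor}\le D\exp\big(-(1-\eta/4)(\ln D)\,t/t_0\big)\le D\exp\big(-(1-\eta/2)\rho't\big).$$
Because $\frac32\ln D+\eta\rho'/2\le\eta L$, we get
$$s_e(t)\le\mathrm e^{-\rho t+\eta L}\qquad(0\le t\le1).\tag{6}$$

**Case 1: $u\ge n^{-1/2}$.** Here $L\le4.5\ell$ by (2), so (3) gives $|u'(1)|=O(\ell Lu)$. Also $u(1-u)\ge n^{-1/2}/2$. By (6),
$$s_e(1-1/L)=O\Big(\frac{u\,n^{4.5\eta}}{\sqrt{n\,u(1-u)}}\Big)=O(n^{-1/5}u).$$
This proves (b) in this case.

**Case 2: $u=n^{-a}$ with $a>1/2$.** Now $A=a\ell$, $\lambda\ge L/3$ and $\rho=(1+a)\ell/2-O(1)$. Put
$$b=\frac a{1+a},\qquad t_*=1-b^2,\qquad\tau=t_*+3\eta<0.92 .$$

*Few components remain at time $\tau$.* Let $t_1=t_*+\eta$. We have $u\,(n/u)^b=1$ and $\sqrt{1-t_1}\le b-\eta/2$. Lemma 5 therefore gives
$$u(t_1)\le u+\tfrac32(n/u)^{-\eta/2}\le\tfrac12 .$$
Apply Lemma 6 with $\kappa=1+\eta$. Since $\kappa t_1\le\tau-\eta$, we get $\mathbb E(1+\eta)^{K_{\tau-\eta}}\le4$. In particular $\mathbb E\binom{K_{\tau-\eta}}j\le4\eta^{-j}$. By Lemma 3, for $t\ge\tau$, $j\ge2$ and large $n$,
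$$2^j\Pr(K_t\ge j)\le4\big(2\eta^{-1}\mathrm e^{-\eta\lambda/2}\big)^j\le4\,\mathrm e^{-j\eta L/7}.$$
Splitting at the constant $j=\lceil7/\eta\rceil$ shows that, for every event $\mathcal E$ and every $t\ge\tau$,
$$\mathbb E[2^{K_t};\,\mathcal E]=O\big(\Pr(\mathcal E)+\mathrm e^{-L}\big).\tag{7}$$

*Consequences for cut sums.* Recall that $u\ge\mathrm e^{-L}$. Taking $\mathcal E=\{K_t\ge2\}$ in (7) gives $z(1)=O(u)$ and $z(\tau)=O(1)$. For $x\ge25L$ we have $x\,\mathrm e^{-x}\le25\,\mathrm e^{-L}\mathrm e^{-\tau x}$. With (4), this gives
$$|u'(1)|\le|z'(1)|=\sum_Cw(C)\,\mathrm e^{-w(C)}\le25L\,z(1)+25\,\mathrm e^{-L}z(\tau)=O(Lu).\tag{8}$$

If a cut containing $e$ has had no ring by time $\tau$, then $e$ is separated at that time. So (7) and (6) give
$$\sum_{C\ni e}\mathrm e^{-\tau w(C)}=O\big(s_e(\tau)+\mathrm e^{-L}\big)=O\big(\mathrm e^{-\rho\tau+\eta L}\big).\tag{9}$$

By (8) and a union bound, it remains to show that
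$$\sum_{C\ni e}\mathrm e^{-(1-1/L)w(C)}=O(n^{-1/10}u).$$

*Small cuts.* Since $\mathcal T$ is covering, small cuts contribute at most $\mathrm e^{3/2}J_e$. Also $\sum_fw_fJ_f\le|\mathcal T|\,|z'(1)|=O(\ell Lu)$. As $e$ is not critical, their contribution is $O(\ell u/\sqrt n)$.

*Other cuts.* By (9), the other cuts contribute at most a constant times
$$\exp\Big(-(\tfrac32-\eta)\lambda\,(1-1/L-\tau)-\rho\tau+\eta L\Big).$$
Using $a\ell\le\lambda\le L$, the exponent is at most
$$-\Big(\tfrac32a(1-t_*)+\tfrac12(1+a)t_*\Big)\ell+7\eta L+O(1)=-\big(a+g(a)\big)\ell+7\eta L+O(1).$$
By (2) and (5), $g(a)\ell\ge\ell/10+7\eta L$. So this contribution is $O(n^{-1/10}u)$, as required. $\square$

## 5. Proof of Theorem 2

For large $n$, the procedure $\mathrm{Step}(G)$ is as follows.

1. If at least $n/2$ vertices have weighted degree below $\ell/2$, simulate the failures once and stop. Return a single vertex if the surviving graph is connected, and two isolated vertices otherwise.
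2. Compute $\lambda$ and $\mathcal T$ by Lemma 8. *Protect* all critical edges.
3. Run $r=\lceil60\ell^2\rceil$ independent copies of the contraction process. Let $\sigma_e$ be the first time at which $e$ is separated in at most $r/\ell$ copies. Find the least $\theta\ge0$ for which the edges with $\sigma_e>\theta$ have total weight at most $nL/100$. Protect these edges too.
4. Independently contract each unprotected edge $e$ with probability $1-p_e^{1/L}$. If it is not contracted, change its failure probability to $p_e^{1-1/L}$. Return the resulting graph.

**Lemma 11.** $\mathrm{Step}$ takes time $\tilde O(m)$. Its output $G'$, with $n'$ vertices, satisfies
$$\mathbb En'\le0.99n,\qquad\mathbb EU(G')=u,\qquad\operatorname{Var}U(G')\le C_1n^{-1/10}u^2$$
for an absolute constant $C_1$.

*Proof.* **Time.** In one copy of the process, compute the minimum spanning tree of the first ring times. An edge stops being separated at the largest time on the tree path between its ends. Path-maximum queries thus give all $\sigma_e$ in time $\tilde O(m)$. Lemmas 8 and 9 handle line 2.

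**Mean.** Line 1 is clearly unbiased. Line 4 is unbiased conditionally on lines 2 and 3, by Lemma 7.

**Size.** The claim is clear if line 1 applies. Otherwise, at least $n/2$ vertices have degree at least $\max(\lambda,\ell/2)\ge L/3$.

Suppose $\lambda$ was computed correctly. The protected weight is at most $nL/100+L\sqrt n\le nL/50$. So at most $0.24n$ vertices have protected degree above $L/6$, and at least $n/4$ vertices have unprotected degree at least $L/6$. Each of these meets a contracted edge with probability at least $1-\mathrm e^{-1/6}>1/7$.

The vertex count falls by at least half the number of vertices that meet contracted edges. It therefore falls by at least $n/56$ in expectation. This leaves room for the $O(n^{-10})$ probability of a wrong $\lambda$.

**Variance.** Since $U(G')\in[0,1]$, its relative variance is at most $(1-u)/u$. If line 1 applies, this is at most $6/\sqrt n$ by Lemma 4. It is also $O(n^{-1/2})$ if $u>1-n^{-1/2}$.

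In the remaining case, apply Proposition 10 with $D=400\ell$. By Lemma 8, Chernoff bounds and a union bound, the following hold with probability $1-O(n^{-8})$:

- $\lambda$ is correct and $\mathcal T$ is covering;
- every edge with $s_e(t_0)\le1/(2\ell)$ has $\sigma_e\le t_0$;
- every edge with $s_e(t_0)\ge2/\ell$ has $\sigma_e>t_0$.

Suppose they hold. By Proposition 10(a), the edges with $s_e(t_0)>1/(2\ell)$ have total weight at most $nL/100$. Hence $\theta\le t_0$. Every unprotected edge therefore satisfies
$$s_e(t_0)<2/\ell=800/D\le D^{-1+\eta/4}$$
for large $n$, and it is not critical. Apply Lemma 7 with $\delta_e=1/L$ on unprotected edges and $\delta_e=0$ on protected edges. By Proposition 10(b), the conditional variance is $O(n^{-1/10})u^2$.

If the listed events fail, we still have $\delta_e\le1/L$, because the computed cut weight is never below $\lambda$. By (2), $s_e(1-1/L)\le u(1-1/L)=O(n^2u)$. Since $|u'(1)|=O(\ell Lu)$, Lemma 7 bounds the conditional variance by $O(n^2\ell)u^2$. This is negligible after multiplication by $O(n^{-8})$.

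The conditional mean always equals $u$, so the variance is the expected conditional variance. $\square$

Let $\mathrm{Reduce}(G,k)$ repeat $\mathrm{Step}$ until at most $k$ vertices remain, and call the result $H$. By Lemma 11, the expected number of steps is $O(\log n)$. The number of edges never increases, so the expected time is $\tilde O(m)$. The successive unreliabilities form a bounded martingale, so $\mathbb EU(H)=U(G)$.

To bound the variance, define the nondecreasing function
$$h(x)=1-B\max(x,k/2)^{-1/10}.$$
Here $B$ is a sufficiently large multiple of $C_1$. Choose $k_0$ large enough that Lemma 11 applies and $h\ge1/2$.

Consider a step from a graph $G$ with $n>k$ vertices, and put $Y=U(G')/U(G)$. By Markov's inequality, $\Pr(n'\le0.995n)\ge1/199$. By Chebyshev's inequality, $\Pr(Y<1/2)\le4C_1n^{-1/10}$. For large $k_0$, the event $\{n'\le0.995n,\ Y\ge1/2\}$ thus has probability at least $1/400$. On this event, $h(n)-h(n')\ge Bn^{-1/10}/2000$. Consequently
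$$\mathbb E[Y^2h(n')]=h(n)\,\mathbb EY^2-\mathbb E\big[Y^2(h(n)-h(n'))\big]\le h(n)+\Big(C_1-\frac B{400\cdot4\cdot2000}\Big)n^{-1/10}\le h(n).$$

So the squared unreliability times $h(\text{number of vertices})$ is a bounded supermartingale. Optional stopping gives
$$\mathbb EU(H)^2\le U(G)^2/h(0)=\big(1+O(k^{-1/10})\big)U(G)^2 .$$
This proves Theorem 2. $\square$

## 6. Proof of Theorem 1

We prove the two time bounds separately, and the algorithm uses the better one. We bound expected times. Stopping at a large constant multiple of the bound makes it worst-case, at a small cost in success probability.

### 6.1 The bound in terms of $m$

**Lemma 12.** For any $M\ge m$, there is an unbiased estimator of $U(G)$ with expected time $\tilde O(M)$ and relative variance $O(M^{-1/20})$.

*Proof.* Enlarge $k_0$ so that $C_0k_0^{-1/10}\le1/2$, and put $k_i=2^{10i}k_0$. For graphs with at most $k_i$ vertices we define an unbiased estimator $\mathrm{Est}_i$. The estimator $\mathrm{Est}_0$ computes $U$ exactly, in constant time. For $i\ge1$, $\mathrm{Est}_i(G)$ averages four independent copies of $\mathrm{Est}_{i-1}(\mathrm{Reduce}(G,k_{i-1}))$.

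By induction, the relative variance of $\mathrm{Est}_i$ is at most
$$\tfrac14\big((1+2^{-i})(1+2^{1-i})-1\big)\le2^{-i}.$$
Its expected time satisfies $T_i\le4T_{i-1}+\tilde O(k_i^2)$, so $T_i=\tilde O(k_i^2)$.

Take the least $i$ with $k_i\ge\sqrt M$ and return $\mathrm{Est}_i(\mathrm{Reduce}(G,k_i))$. $\square$

Take $M=m$ and average $O(1+m^{-1/20}\varepsilon^{-2})$ independent copies. By Chebyshev's inequality, this gives a $(1\pm\varepsilon)$-approximation in time
$$\tilde O(m+m^{19/20}\varepsilon^{-2}).\tag{10}$$

### 6.2 The bound in terms of $n$

Put $c=\eta^2/64$ and $\Lambda=\ln(n/\varepsilon)$. If $n$ is bounded, compute $u$ exactly. If $\varepsilon^{-2}\le n^{1/20}$, then (10) is already $\tilde O(m)$. So assume that $n$ is large and $\varepsilon^{-2}>n^{1/20}$, and compute $\lambda$.

**Case A: $\lambda\ge100\Lambda$.** Lemma 3 gives $2^j\Pr(K_t\ge j)\le(2n\,\mathrm e^{-\lambda t/2})^j$ for $j\ge2$. Summing over $j$ gives
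$$0\le z(1)-u\le16n^3\mathrm e^{-3\lambda/2},\qquad z(1/10)\le1 .$$
Cuts of weight above $1.4\lambda$ contribute at most $\mathrm e^{-1.26\lambda}z(1/10)$ to $z(1)$. Since $u\ge\mathrm e^{-\lambda}$, both this contribution and $z(1)-u$ are at most $\varepsilon u/10$.

It therefore suffices to estimate $\sum_C\mathrm e^{-w(C)}$ over the cuts that 2-respect some tree of a covering family $\mathcal T$. We use the coverage estimator of [15].

Put $Z=\sum_TZ_T$. Draw $T$ with probability $Z_T/Z$, and then draw $C$ by Lemma 9. Return $Z$ divided by the number of trees of $\mathcal T$ that $C$ 2-respects. This number can be found in time $O(n\ell)$. The estimator is unbiased and lies in $[Z/|\mathcal T|,Z]$. So $O(\ell\varepsilon^{-2})$ samples suffice, at a total cost of $\tilde O(m+\varepsilon^{-2})$ apart from the counting.

The counting can be done much faster than $O(n\ell)$ per sample, using the range-query idea of [4]. In a preorder of $T$, each side of a cut that 2-respects $T$ is a union of $O(1)$ intervals. For each pair $T,T'\in\mathcal T$, represent the edges of $T'$ as points whose coordinates are the positions of their ends in this preorder. Then $|C\cap T'|$ is a sum of $O(1)$ rectangle counts. A range tree answers these in polylogarithmic time after $\tilde O(n)$ preprocessing. Case A therefore takes time $\tilde O(m+\varepsilon^{-2})$.

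**Case B: $\lambda<100\Lambda$.** We first contract well-connected parts, as is also done in [5, 6]. We then sparsify without bias, in the spirit of [4], using Proposition 10 to choose the sampling rates.

We use one routine fact. After $\tilde O(m)$ preprocessing, a random edge set with independent inclusion probabilities $q_e$ can be drawn in expected time $\tilde O(1+\sum_eq_e)$. To do so, group the probabilities by powers of two, with one last group for those below $1/m$. Within each group, use geometric jumps followed by rejection.

*Reducing the total weight.* Let $t=1/\lceil200\Lambda\rceil$. Run $\lceil4\log_2n\rceil$ copies of the process to time $t$. Contract every edge that is separated in none of them, and call the result $H$.

With probability at least $1-n^{-2}$, all contracted edges have $s_e(t)\le1/2$. By (1), they then have $s_e(1)\le2^{-200\Lambda}$. If $G$ disconnects and $H$ does not, some contracted edge is separated at time $1$. Since $u\ge\mathrm e^{-100\Lambda}$,
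$$0\le u-U(H)\le n^22^{-200\Lambda}\le\varepsilon u/10 .$$
Also $t\,\mathbb EW_t\le\int_0^t\mathbb EW_s\,ds\le n$. By Markov's inequality, $H$ has total weight $\tilde O(n)$ with probability at least $0.99$. Assume that both events hold.

Let $\nu$ be the number of vertices of $H$. If $\nu\le\sqrt n$, then $H$ has at most $n$ edges, and (10) finishes the proof. So assume $\nu>\sqrt n$. From now on $u$, $s_e$ and $L$ refer to $H$. By (2), $L=O(\Lambda)$.

*Flagging edges.* Apply Lemmas 8 and 9 to $H$ and *flag* its critical edges. Put
$$D=\nu^{\eta/4},\qquad r=\lceil D\nu^{-3c}\rceil,$$
so that $D^{-1+\eta/4}=\nu^{4c}/D$.

Simulate $r$ copies of the process on $H$ up to time $1$. Find the least $\theta\in[0,1]$ at which the edges separated in at least one copy have total weight at most $\nu^{1-2c}L$. Flag those edges too. If no such $\theta$ exists, flag nothing further. In either event, the flagged weight is $O(\nu^{1-2c}L)$.

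Each simulation takes expected time $\tilde O(n)$, because the total weight is $\tilde O(n)$. To find $\theta$, use binary search on the at most $r\nu$ merge times. At a candidate time, sort the vertices by their vectors of $r$ block labels and then scan the edges. The total cost is
$$\tilde O(m+rn)=\tilde O(m+n^{1+\eta/4}).$$
This is $\tilde O(m+n^{1-c}\varepsilon^{-2})$, since $\varepsilon^{-2}>n^{1/20}$ and $\eta/4+c<1/20$.

Suppose $u\le1-\nu^{-1/2}$, and take $t_0$ from Proposition 10. By part (a), the expected weight separated in some copy at time $t_0$ is at most $2r\nu L/D\le4\nu^{1-3c}L$. So, with probability $1-o(1)$, $\theta$ exists and $\theta\le t_0$.

An edge with $s_e(t_0)>\nu^{4c}/D$ is separated at time $t_0$ in some copy, except with probability at most $\exp(-\nu^c)$. It is then also separated at time $\theta$. Hence, with probability $1-o(1)$, Proposition 10(b) applies to every unflagged edge. Assume this, and fix the flags for all the trials below.

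*One trial.* Let $\delta=L^{-2}$. Put $\gamma_e=\delta/4$ for unflagged edges and $\gamma_e=\delta\nu^{-2c}/4$ for flagged edges. Build a graph $H'$ by treating the edges independently:

- If $1-p_e\ge\gamma_e$, keep $e$ unchanged.
- Otherwise, with probability $(1-p_e)/\gamma_e$, keep $e$ and give it failure probability $1-\gamma_e$. With the remaining probability, delete it, that is, give it failure probability $1$.

Since $1-p_e\le w_e$, the expected number of edges kept is at most $\sum_ew_e/\gamma_e=\tilde O(n)$. So $H'$ can be drawn in expected time $\tilde O(n)$.

The new failure probability $P_e$ has mean $p_e$. For a modified edge, $p_e>1/2$ and $\operatorname{Var}P_e\le\gamma_ew_e$. Thus $\ln(\mathbb EP_e^2/p_e^2)\le4\gamma_ew_e$, and Lemma 7 applies with $\delta_e\le4\gamma_e\le\delta$.

We bound the maximum in Lemma 7 by Proposition 10(b) on unflagged edges, and by (3) on flagged edges. This gives
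$$\mathbb EU(H')=u,\qquad\operatorname{Var}U(H')=O(\nu^{-1/10}+\nu^{-2c})\,u^2=O(n^{-c})\,u^2 .$$
If instead $u>1-\nu^{-1/2}$, the same variance bound follows directly from $\operatorname{Var}U(H')\le u(1-u)$.

Finish the trial by applying Lemma 12 to $H'$ with $M=\max(n,|E(H')|)$, or by returning $1$ if $H'$ is disconnected. The trial is an unbiased estimator of $U(H)$, with expected time $\tilde O(n)$ and relative variance $O(n^{-c})$.

Averaging $O(1+n^{-c}\varepsilon^{-2})$ trials estimates $U(H)$ within a factor $1\pm\varepsilon/2$ with probability at least $0.99$. The result lies in $(1\pm\varepsilon)U(G)$. The total time is $\tilde O(m+n^{1-c}\varepsilon^{-2})$, and all failure probabilities sum to less than $1/4$. This proves Theorem 1. $\square$

We do not know whether time $\tilde O(m+\varepsilon^{-2})$ is achievable for all graphs.
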